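\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,enumitem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\e}{\varepsilon}
\newcommand{\G}{\Gamma}
\newcommand{\tM}{\widetilde M}
\newcommand{\cL}{\mathcal L}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\norm}[1]{\lVert #1\rVert}

\title{Beyond Selberg's exponent in the circle problem in variable curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
The circle problem on a closed negatively curved surface asks for the number of points of an orbit of the fundamental group in a large disc of the universal cover. For hyperbolic surfaces Selberg bounded the error term by the power $2/3$ of the main term. We show that the exponent $2/3$ can be lowered, at every pair of points, whenever the curvature is strictly $9/16$-pinched and not constant. The proof uses bounds for transfer operators, a count of close pairs of orbit points, and Katok's entropy rigidity theorem. The case of constant curvature remains open.
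\end{abstract}
\maketitle

\section{Introduction}
Let $M=\G\backslash\tM$ be a closed orientable surface with a smooth metric of negative curvature $K$, and let $h$ be the topological entropy of its geodesic flow. For $z,w\in\tM$ the circle problem concerns the behaviour, as $X\to\infty$, of
\[
N(z,w,X)=\#\{\gamma\in\G;\ e^{h\,d(z,\gamma w)}\le X\}.
\]
For $K=-1$, and more generally for cofinite Fuchsian groups, Selberg proved that
\begin{equation}\label{selberg}
N(z,w,X)=\sum_j c_j(z,w)X^{s_j}+O(X^{2/3}),
\end{equation}
where the finite sum comes from the small eigenvalues of the Laplacian. The expected error term is $O(X^{1/2+\e})$.

Most improvements of \eqref{selberg} involve an average over the points. For the modular group Petridis and Risager lowered the exponent by averaging the centre locally \cite{PR1} and over Heegner points of large discriminant \cite{PR2}, and Bir\'o \cite{Biro} lowered it in local square mean. For cocompact groups Chatzakos and Dimakis \cite{CD} reached the expected exponent for almost all points. At Heegner points of different discriminants, Chatzakos, Cherubini, Lester and Risager \cite{CCLR} saved a power of $\log X$. We know of no surface of finite area for which a power of $X$ has been saved at every pair of points.

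In variable curvature the Laplacian no longer governs the problem. Margulis \cite{Mar} proved that $N(z,w,X)\sim C(z,w)X$ with $C(z,w)>0$. Using Dolgopyat's estimates \cite{Dol}, Pollicott and Sharp \cite{PS} obtained an error term $O(X^{1-c})$ with a small unspecified $c>0$. We assume throughout that
\begin{equation}\label{pinch}
-\beta^2\le K\le-\alpha^2,\qquad 0<\alpha\le\beta<\tfrac43\alpha .
\end{equation}
Our main theorem says that every such metric, except possibly the hyperbolic ones, admits an exponent smaller than Selberg's.

\begin{theorem}\label{main}
Assume \eqref{pinch} and that $K$ is not constant. There is $c>0$, depending only on $M$, such that for all $z,w\in\tM$
\[
N(z,w,X)=\sum_j X^{s_j}P_j(\log X)+O_{z,w}(X^{2/3-c}).
\]
The sum is finite, the $P_j$ are polynomials depending on $z$ and $w$, and the numbers $hs_j$ are poles of the Poincar\'e series $Z(s)=\sum_{\gamma\in\G}e^{-s\,d(z,\gamma w)}$.
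\end{theorem}

From \eqref{selberg} one gets an asymptotic formula in annuli of area $X^{2/3+\e}$. In non-constant curvature we can take thinner annuli.

\begin{theorem}\label{annuli}
Under the same assumptions, for all $z,w$ and uniformly for $X^{2/3-c/2}\le Y\le X$,
\[
N(z,w,X+Y)-N(z,w,X)\sim C(z,w)Y.
\]
\end{theorem}

\begin{remark}
We do not improve \eqref{selberg} for $K=-1$. Our saving comes from the difference $h/2-\mathcal P$, where $\mathcal P$ is the topological pressure of minus one half of the expansion rate of the flow. This difference vanishes exactly when $K$ is constant, see Lemma \ref{pressure}.
\end{remark}

The error term in \eqref{selberg} comes from frequencies $T$ close to $X^{1/3}$. At these frequencies we cut a geodesic arc into three pieces and fix the middle one, of length $m$, say. The sum over the outer pieces is then a bilinear form whose effective frequency is $T/J$, where $J$ is the expansion along the middle piece. A count of close pairs of orbit points shows that, on average over the frequency, only the diagonal terms in the norms of this form matter. Summing over the middle piece gives Selberg's bound multiplied by $e^{-hm/2}\sum J^{-1/2}$, and this factor decays exponentially in $m$ unless $K$ is constant. For the lower frequencies we let a transfer operator sum over a long middle piece.

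\begin{remark}
Several of the tools have earlier sources. The use of a coding of $\G$ in this problem follows \cite{PS}. Proposition \ref{resolvent} is a version of Tsujii's transversality argument \cite{Tsu}, and the strip that it gives agrees with the band structure found by Faure and Tsujii \cite{FT}. Dang and Rivi\`ere \cite{DR} continued $Z(s)$ to the whole plane. Averaging over the frequency, in order to pass the Ehrenfest time, was used by Jakobson and Naud \cite{JN} and Dyatlov \cite{Dya} to count resonances.
\end{remark}

\section{The circle at infinity}
We fix $z$ and $w$, and write $o=w$ and $|g|=d(o,go)$ for $g\in\G$. Since $\alpha\le h\le\beta$, the assumption \eqref{pinch} gives
\begin{equation}\label{ineq}
\beta<\tfrac43h,\qquad 2\alpha-\tfrac12h>\beta,\qquad 2\alpha-h>\tfrac12\beta .
\end{equation}
By Margulis' theorem and compactness, any disc of radius $R$ contains $O(e^{hR})$ points of an orbit.

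We identify the boundary of $\tM$ with the circle $S$ of unit vectors at $o$. The angle between $\xi,\eta\in S$ is $|\xi-\eta|$, and $\theta(p)\in S$ is the direction of a point $p\neq o$. Let $v(p,\xi)$ be the unit vector at $p$ pointing to $\xi$. The Busemann function $B_\xi$ is defined by $\nabla B_\xi=-v(\cdot,\xi)$ and $B_\xi(o)=0$. It satisfies
\begin{equation}\label{cocycle}
B_\xi(gp)=B_\xi(go)+B_{g^{-1}\xi}(p).
\end{equation}

Hurder and Katok \cite{HK} proved that the weak stable and unstable distributions of a smooth volume preserving Anosov flow on a closed $3$-manifold are $C^{1+\nu}$ for every $\nu<1$. The endpoint of a unit vector is its projection to the transversal $S$ along the weak stable foliation. Hence $v(p,\xi)$ is $C^{1+\nu}$, with $\partial_\xi v\ne0$. It follows that $B_\xi(p)$ is $C^{1+\nu}$ in $(p,\xi)$, and that $\G$ acts on $S$ by $C^{1+\nu}$ diffeomorphisms.

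For $\eta\ne\xi$ put $G(\eta,\xi)=\min_p(B_\eta(p)+B_\xi(p))$. The minimum is attained along the geodesic from $\eta$ to $\xi$. By \eqref{cocycle},
\begin{equation}\label{Ginv}
G(\eta,g\xi)=G(g^{-1}\eta,\xi)+B_\eta(go)-B_\xi(g^{-1}o).
\end{equation}

\begin{lem}\label{twist}
Off the diagonal $G$ is $C^{1+\nu}$. The mixed derivative $G_{\eta\xi}$ exists, is $C^\nu$, and vanishes nowhere. Moreover $G_\eta(\eta,\xi)=\partial_\eta B_\eta(p)$ for every $p$ on the geodesic from $\eta$ to $\xi$.
\end{lem}
\begin{proof}
Locally, let $p(\eta,\xi)$ be the intersection of this geodesic with a fixed smooth transversal curve. It solves $v(p,\eta)=-v(p,\xi)$. Horocycles have positive geodesic curvature, so the implicit function theorem shows that $p$ is $C^{1+\nu}$ and $\partial_\xi p\ne0$. As $p$ is a critical point of $B_\eta+B_\xi$, we have $G_\eta=(\partial_\eta B_\eta)(p)$. Therefore $G_{\eta\xi}=-\langle\partial_\eta v(p,\eta),\partial_\xi p\rangle$. The first vector is a non-zero normal to the geodesic and the second is transversal to it.
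\end{proof}

The next lemma lets us move a distant point to infinity. By compactness its constants do not depend on the base point $o$.

\begin{lem}\label{approx}
Let $r=d(o,p)$ be large and let $\xi=\theta(p)$.
\begin{enumerate}[label=(\roman*)]
\item If $d(o,y)\ll1$, the angle at $y$ between $p$ and $\xi$ is $O(e^{-2\alpha r})$.
\item If $d(o,y)\ll1$ or $|\theta(y)-\xi|\gg1$, then $d(y,p)=r+B_\xi(y)+O(e^{-2\alpha r})$.
\item If $|\eta-\xi|\gg1$, then
\[
B_\eta(p)=r+G(\eta,\xi)+O(e^{-2\alpha r}),\qquad \partial_\eta B_\eta(p)=G_\eta(\eta,\xi)+O(e^{-2\alpha r}).
\]
\end{enumerate}
\end{lem}
\begin{proof}
The ray from $y$ to $\xi$ passes within $O(e^{-\alpha r})$ of $p$, and a disc of radius $\rho\le1$ around $p$ is seen from $y$ under an angle $O(\rho e^{-\alpha r})$. This proves (i). It follows that $d(\cdot,p)-B_\xi$ has gradient $O(e^{-2\alpha r})$ on bounded sets, which gives (ii) for bounded $y$.

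In the other case of (ii), the geodesics from $y$ to $p$ and to $\xi$ both meet a fixed disc $D$ around $o$. Hence $d(y,p)=\min_{y'\in D}(d(y,y')+d(y',p))$, and similarly for $B_\xi(y)$, so the bounded case applies. Letting $y$ tend to $\eta$ in these minima gives the first part of (iii).

Finally $\partial_\eta B_\eta(p)=G_\eta(\eta,\xi')$, where $\xi'$ is the endpoint of the geodesic from $\eta$ through $p$. This geodesic meets $D$, so $|\xi'-\xi|\ll e^{-2\alpha r}$ by (i).
\end{proof}

Let $\Phi^\tau$ be the geodesic flow. For a unit vector $v(p,\xi)$, let $\varphi(v(p,\xi))\in[\alpha,\beta]$ be the curvature at $p$ of the horocycle centred at $\xi$.

\begin{lem}\label{deriv}
If $|\xi-\theta(g^{-1}o)|\gg1$, then the ray from $o$ to $g\xi$ passes at bounded distance from $go$, and
\[
|g'(\xi)|\asymp\exp\Big(-\int_0^{|g|}\varphi(\Phi^\tau v(o,g\xi))\,d\tau\Big).
\]
\end{lem}
\begin{proof}
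The first claim is the thinness of triangles. Put $\zeta=g\xi$, so that $|g'(\xi)|^{-1}=|\partial_\zeta v(go,\zeta)|$. Moving $go$ by a bounded distance changes this quantity by a bounded factor, so we may move it to the ray. Since $\partial_\zeta v\perp v$, the function $\partial_\zeta B_\zeta$ is constant on the geodesics ending at $\zeta$. These approach each other at the rate $\varphi$. Thus its gradient $-\partial_\zeta v$ grows along the ray at the rate $\varphi$.
\end{proof}

\section{Close pairs of orbit points}
The following estimate controls the off-diagonal terms in all our mean values.

\begin{prop}\label{pairs}
Let $y\in\tM$ and let $\delta>0$ be small. The number of pairs $p\ne p'$ in $\G y$ with
\[
d(o,p)\le n,\qquad |d(o,p)-d(o,p')|\le\delta,\qquad|\theta(p)-\theta(p')|\le\delta
\]
is $O(e^{2hn}\delta^{2h/\beta})$.
\end{prop}
\begin{proof}
Put $L=\beta^{-1}\log(1/\delta)$. Write $p=g^{-1}y$ and $p'=g^{-1}y'$, and let $u=go$, $r=d(u,y)$ and $\ell=d(y,y')$. We have to count the pairs $(y',u)$. Since $1\ll\ell\ll\delta e^{\beta r}$, we have $r\ge L-O(1)$. The segments from $u$ to $y$ and $y'$ stay at bounded distance for a time $L-O(1)$, so
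\begin{equation}\label{ell}
\ell\le2(r-L)+O(1).
\end{equation}
In particular $u$ is at distance at least $L-O(1)$ from the segment $[y,y']$. We fix $y'$ and count the possible $u$.

Let $D(\tau)$, $0\le\tau\le\ell$, be the distance from $u$ to the point of $[y,y']$ with parameter $\tau$. Then $D''=k(1-D'^2)$, where $k\asymp1$ is the curvature of a circle centred at $u$. So $\operatorname{artanh}D'$ increases at a rate $\asymp1$. As $|D(\ell)-D(0)|\le\delta$, there is $\tau_0$ with $|D'(\tau_0)|\le1/2$. Hence $D(\tau)=D(\tau_0)+|\tau-\tau_0|+O(1)$, which forces $\tau_0=\ell/2+O(1)$. If $y_0$ is the midpoint of $[y,y']$, we conclude that
\[
L-O(1)\le d(y_0,u)\le n-\ell/2+O(1),
\]
and that the ray from $y_0$ through $u$ meets the segment at an angle bounded away from $0$ and $\pi$. Let $\xi$ be the endpoint of this ray. Lemma \ref{approx}(ii), with base point $y_0$, gives
\[
B_\xi(y)-B_\xi(y')\ll\delta+e^{-2\alpha L}\ll\delta .
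\]

The left-hand side equals $\int_0^\ell\cos\vartheta_\xi(\tau)\,d\tau$, where $\vartheta_\xi(\tau)$ is the angle between the segment and the direction of $\xi$. As $\xi$ moves on one side of the line through $y$ and $y'$, all these angles change monotonically in the same sense. Parametrize $\xi$ by the angle at $y_0$. In our range of $\xi$, and for $\tau$ in an interval of length $\gg1$ around $\ell/2$, we have $|\partial_\xi\cos\vartheta_\xi(\tau)|\gg1$. Therefore $\xi$ lies in one of two arcs, each seen from $y_0$ under an angle $O(\delta)$.

The rays from $y_0$ to such an arc are still at bounded distance from each other at time $L$. So $u$ lies in one of two discs of radius $n-L-\ell/2+O(1)$, and there are $O(e^{h(n-L-\ell/2)})$ choices for it. Summing over the $y'$ allowed by \eqref{ell} gives $O(e^{2h(n-L)})$.
\end{proof}

\section{Bounds for transfer operators}
Fix a finite symmetric set of generators of $\G$. By a theorem of Cannon \cite{Can}, there is a finite directed graph, with edges labelled by generators and with an initial vertex from which every vertex can be reached, having the following property: the paths from the initial vertex spell geodesic words and represent each element of $\G$ exactly once.

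We use the same letter for a path and for the element that it represents. A path is determined by this element and its first vertex. Paths trace uniform quasi-geodesics in $\tM$, so by the Morse lemma
\begin{equation}\label{additive}
|xy|=|x|+|y|+O(1)
\end{equation}
for every concatenation $xy$. Let $\cQ$ be the set of vertices lying on a two-sided infinite path. We call a path \emph{inner} if its endpoints, and hence all its vertices, are in $\cQ$. For paths $u$ and $b$ we put
\[
r_u=d(u^{-1}z,o),\qquad\eta_u=\theta(u^{-1}z),\qquad\xi_b=\theta(bo).
\]

\begin{lem}\label{arcs}
For each $q\in\cQ$ there are disjoint sets $U_q,V_q\subset S$, each a finite union of closed arcs of positive length, such that the following holds for inner paths $x$ from $q$ to $q'$.
\begin{enumerate}[label=(\roman*)]
\item We have $x^{-1}U_q\subset U_{q'}$ and $xV_{q'}\subset V_q$.
\item There are numbers $J_x$ with $e^{\alpha|x|}\ll J_x\ll e^{\beta|x|}$, such that $|(x^{-1})'|\asymp J_x^{-1}$ on $U_q$ and $|x'|\asymp J_x^{-1}$ on $V_{q'}$.
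\item As $x$ runs through the inner paths with $k$ edges, the sets $xV_{q'}$ have bounded overlap, uniformly in $k$. So do the sets $x^{-1}U_q$.
\item If $u$ is a long path ending at $q$, and $b$ is a long path starting at $q'$, then $\eta_u\in U_q$ and $\xi_b\in V_{q'}$, at distance $\gg1$ from the ends of the arcs. Moreover
\[
\eta_{ux}=x^{-1}\eta_u+O(e^{-2\alpha|u|}),\qquad\xi_{xb}=x\xi_b+O(e^{-2\alpha|b|}).
\]
\end{enumerate}
\end{lem}
\begin{proof}
Let $K_q^+$ be the set of limits of $x_1\cdots x_ko$ over infinite paths starting at $q$. Let $K_q^-$ be the set of limits of $(x_{-k}\cdots x_{-1})^{-1}o$ over infinite paths ending at $q$. These sets are compact, and disjoint by \eqref{additive}. For long $x$ the direction $\theta(x^{-1}o)$ is close to $K_{q'}^-$. By Lemma \ref{deriv}, $|x'|\ll e^{-\alpha|x|}$ on a fixed neighbourhood of $K_{q'}^+$.

Let $W_q$ be the closed $\rho$-neighbourhood of $K_q^+$, with $\rho$ small. Let $V_q$ be the union of the sets $xW_{q'}$ over all inner paths from $q$, including the empty one. Long paths contribute subsets of $W_q$. So $V_q$ is a finite union of arcs within $O(\rho)$ of $K_q^+$. We define $U_q$ symmetrically. This gives (i).

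Differentiating \eqref{Ginv} in both variables gives
\[
G_{\eta\xi}(\eta,x\xi)\,x'(\xi)=G_{\eta\xi}(x^{-1}\eta,\xi)\,(x^{-1})'(\eta).
\]
Thus $|x'(\xi)|\asymp|(x^{-1})'(\eta)|$ for all $\eta\in U_q$ and $\xi\in V_{q'}$. Together with Lemma \ref{deriv} this proves (ii).

If $\zeta\in xV_{q'}$, then $xo$ is at bounded distance from the ray to $\zeta$. By the Morse lemma only $O(1)$ elements of word length $k$ have this property. The same applies to $x^{-1}U_q$, which proves (iii).

A long path has a loop among its first $O(1)$ edges and among its last $O(1)$ edges. So $\eta_u$ is close to $K_q^-$ and $\xi_b$ is close to $K_{q'}^+$. For a single edge $x$ the estimates in (iv) are Lemma \ref{approx}(i). In general we add one edge at a time, and by (ii) the errors form a geometric series.
\end{proof}

Let $\mathcal X_m$ be the set of inner paths $x$ with $|x|\ge m$ such that no proper initial segment has this property. The next lemma is the only place where we use that $K$ is not constant.

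\begin{lem}\label{pressure}
If $K$ is not constant, there is $c_0>0$, depending only on $M$, such that
\[
\sum_{x\in\mathcal X_m}J_x^{-1/2}\ll e^{(h/2-c_0)m}.
\]
\end{lem}
\begin{proof}
By Lemma \ref{deriv}, $J_x\asymp\exp\int_0^m\varphi(\Phi^\tau v_x)\,d\tau$, where $v_x\in S$ and $\Phi^mv_x$ is based at bounded distance from $xo$. Projected to $M$, the $v_x$ form a union of $O(1)$ sets that are $(m,\rho)$-separated for a fixed $\rho>0$. So the sum is $O(e^{(\mathcal P+\e)m})$, where $\mathcal P$ is the pressure of $-\varphi/2$. An equilibrium state $\mu$ for this potential satisfies
\[
\mathcal P=\tfrac12h_\mu+\tfrac12\Big(h_\mu-\int\varphi\,d\mu\Big).
\]
We have $h_\mu\le h$. By Bowen and Ruelle \cite{BR}, $h_\mu\le\int\varphi\,d\mu$, with equality only for the Liouville measure. Hence $\mathcal P<h/2$ unless the Liouville measure has entropy $h$. By Katok's theorem \cite{Kat} this happens only if $K$ is constant.
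\end{proof}

On a finite union of arcs we equip $H^1$ with the norms
\[
\norm f_\Lambda^2=\norm f_2^2+\Lambda^{-2}\norm{f'}_2^2,\qquad\Lambda\ge1.
\]
The dual norm is denoted by $\norm\cdot_\Lambda^*$. For $s=\sigma+it$ we define an operator on $\bigoplus_{q\in\cQ}H^1(U_q)$ by
\[
(\cL_sf)_q(\eta)=\sum_{x:\,q\to q'}e^{-sB_\eta(xo)}f_{q'}(x^{-1}\eta),
\]
where the sum is over inner edges. We omit the index $q$ from now on.

\begin{prop}\label{resolvent}
The operator $(1-\cL_s)^{-1}$ is meromorphic in $\sigma>0$. If $\sigma$ lies in a compact subset of $(\beta/2,\infty)$ and $|t|$ is large enough, it exists and is uniformly bounded in the norm $\norm\cdot_{|t|}$.
\end{prop}
\begin{proof}
By \eqref{cocycle}, $\cL_s^kf=\sum_xe^{-s\phi_x}f_x$, summed over the inner paths from $q$ with $k$ edges. Here $f_x=f\circ x^{-1}$ and $\phi_x(\eta)=B_\eta(xo)=|x|+O(1)$. Let $\ell_k=\min|x|$, so that $\ell_k\gg k$. We have
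\begin{equation}\label{derivative}
(\cL_s^kf)'=-s\sum_x\phi_x'e^{-s\phi_x}f_x+\sum_xe^{-s\phi_x}f_x'.
\end{equation}
Lemma \ref{arcs} gives $\norm{f_x'}_2^2\ll J_x^{-1}\int_{x^{-1}U_q}|f'|^2$ and $\sum_xJ_x^{-1}\ll1$. By Cauchy--Schwarz, the last sum in \eqref{derivative} has $L^2$-norm $O(e^{-\sigma\ell_k}\norm{f'}_2)$. The other sum, and $\cL_s^kf$ itself, have $L^2$-norm $O_{k,s}(\norm f_2)$. As $H^1$ embeds compactly in $L^2$, the essential spectral radius of $\cL_s$ is less than $1$ for $\sigma>0$. The first claim therefore follows from the second by the analytic Fredholm theorem.

Let $T=|t|$. We split the paths into $O(k)$ classes according to $J\le J_x<2J$, and fix a class. By \eqref{Ginv},
\[
\phi_x'(\eta)=G_\eta(\eta,x\xi)+O(1/J),\qquad\xi\in V_{q'}.
\]
The set $xV_{q'}$ contains an arc of length $\asymp1/J$, and these arcs have bounded overlap. By Lemma \ref{twist}, $G_\eta(\eta,\cdot)$ is monotone with non-vanishing derivative on $S\setminus\{\eta\}$. Hence, for each $\eta$, an interval of length $1/J$ contains $O(1)$ of the numbers $\phi_x'(\eta)$.

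Cut $U_q$ into arcs $I$ of length $\asymp J/T$. For fixed $k$ and $T\to\infty$, the functions $t\phi_x$ are linear on $I$ up to $o(1)$, and $\phi_x$, $\phi_x'$ are constant on $I$ up to $o(1)$. So for $T\ge T(k)$ and $j=0,1$ the large sieve inequality gives
\[
\int_I\Big|\sum_xc_x(\phi_x')^je^{-s\phi_x}\Big|^2\ll|I|\sum_x|c_x|^2e^{-2\sigma|x|}
\]
for all complex $c_x$, with a constant independent of $k$. We write $f_x(\eta)=f_x(y)+\int_y^\eta f_x'$, apply Minkowski's inequality, and average over $y\in I$. This gives
\[
\int_I\Big|\sum_x(\phi_x')^je^{-s\phi_x}f_x\Big|^2\ll\sum_xe^{-2\sigma|x|}\int_I\big(|f_x|^2+|I|^2|f_x'|^2\big).
\]
By Lemma \ref{arcs}(ii) and (iii), the sum over $I$ is $O(\max_xJ_xe^{-2\sigma|x|}\norm f_T^2)$. Altogether
\[
\norm{\cL_s^kf}_T\ll k\,e^{-(\sigma-\beta/2)\ell_k}\norm f_T .
\]
We fix $k$ so large that $\cL_s^k$ has norm at most $1/2$. Since $\cL_s$ is uniformly bounded in $\norm\cdot_T$, the Neumann series gives the claim.
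\end{proof}

\section{Mean values of the Poincar\'e series}
We begin with H\"ormander's $L^2$ estimate for oscillatory integrals, in a form that needs only the regularity given by Lemma \ref{twist}.

\begin{lem}\label{osc}
Let $U,V$ be intervals of length $\asymp1$. Let $\Psi$ be a real function on $U\times V$ such that $\Psi,\Psi_\eta,\Psi_\xi,\Psi_{\eta\xi}$ are bounded in $C^\nu$ and $|\Psi_{\eta\xi}|\gg1$. Suppose that $\Re\lambda\ll1$ and $|\Im\lambda|\asymp\Lambda\ge1$. Then every complex measure $\mu$ on $V$ satisfies
\[
\Big\lVert\int e^{-\lambda\Psi(\cdot,\xi)}d\mu(\xi)\Big\rVert_\Lambda\ll\Lambda^{-\nu/2}\norm\mu_\Lambda^*.
\]
\end{lem}
\begin{proof}
We may write $\mu(f)=\int(u_0f+\Lambda^{-1}u_1f')$ with $\norm{u_j}_2\le\norm\mu_\Lambda^*$. It therefore suffices to show that an operator with kernel $Ae^{-i\Im(\lambda)\Psi}$, with $A$ bounded in $C^\nu$, has norm $O(\Lambda^{-\nu/2})$ on $L^2$. Its product with its adjoint has kernel
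\[
\int_UA(\eta,\xi)\overline{A(\eta,\xi')}\,e^{-i\Im(\lambda)(\xi-\xi')\psi(\eta)}d\eta,\qquad\psi=\frac{\Psi(\cdot,\xi)-\Psi(\cdot,\xi')}{\xi-\xi'}.
\]
Here $\psi'$ is an average of $\Psi_{\eta\xi}$, so it is bounded in $C^\nu$ and $|\psi'|\gg1$. With $\psi$ as the variable, this is the Fourier transform of a $C^\nu$ function on an interval. It is thus $O((\Lambda|\xi-\xi'|)^{-\nu})$, and Schur's test finishes the proof.
\end{proof}

We write $\mathbb E_T$ for the average over $T/2\le|t|\le2T$.

\begin{lem}\label{dual}
Let $\mu_t=\sum_jc_je^{-itr_j}\delta_{\xi_j}$ be a measure on an interval of length $\asymp1$, with $T^{O(1)}$ terms and $|c_j|\le1$. Then
\[
\mathbb E_T(\norm{\mu_t}_\Lambda^*)^2\ll\Lambda\,\#\{(j,j');\ |r_j-r_{j'}|\le1/T,\ |\xi_j-\xi_{j'}|\le T^\e/\Lambda\}.
\]
\end{lem}
\begin{proof}
The square of the norm is $\sum c_j\overline{c_{j'}}e^{-it(r_j-r_{j'})}k(\xi_j,\xi_{j'})$, where $k$ is the Neumann Green function of $1-\Lambda^{-2}\partial^2$. It satisfies $k(\xi,\xi')\ll\Lambda e^{-\Lambda|\xi-\xi'|}$. We majorize the average by a Fej\'er kernel whose Fourier transform is supported in $[-1/T,1/T]$. The pairs with $|\xi_j-\xi_{j'}|>T^\e/\Lambda$ contribute $O(\Lambda)$ in total.
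\end{proof}

Let $\mathcal A_n$ be the set of paths $a$ from the initial vertex with $|a|\ge n$ such that no proper initial segment has this property. Let $\mathcal B_n$ be the set of all paths $b$ with $|b|\ge n$ such that no proper final segment has this property. We split
\[
Z(s)=Z_n(s)+\widetilde Z_n(s),
\]
where $\widetilde Z_n$ is the sum over the paths $ayb$ with $a\in\mathcal A_n$, $b\in\mathcal B_n$, and $y$ arbitrary, possibly empty. By \eqref{additive} there is a constant $C_0$ such that $Z_n$ contains all terms with $d(z,\gamma w)\le2n-C_0$, and none with $d(z,\gamma w)>2n+C_0$.

\begin{prop}\label{long}
The series $Z(s)$ continues meromorphically to $\sigma>0$. Let $\sigma$ lie in a compact subset of $(\beta/2,\infty)$. For large $|t|$ there are no poles and $Z(s)\ll|t|^{3/2}$. If $T$ is large and $T\le e^{\beta n}\le T^2$, then
\[
\mathbb E_T|\widetilde Z_n(\sigma+it)|\ll T^{1/2+\e}e^{(h-2\sigma)n}.
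\]
\end{prop}
\begin{proof}
Let $n$ be large, let $T\asymp1+|s|$, and assume first that $\sigma>h$. Let $u$ run through the paths that begin with an element of $\mathcal A_n$ and end in $\cQ$. Define
\[
F(\eta)=\sum_be^{-sB_\eta(bo)},\qquad\eta\in U_q,
\]
summed over the $b\in\mathcal B_n$ starting at $q$. By Lemma \ref{approx}(ii), $d(z,ubo)=r_u+B_{\eta_u}(bo)+O(e^{-2\alpha|u|})$. Hence
\[
\widetilde Z_n(s)=\sum_ue^{-sr_u}F(\eta_u)+E_1,\qquad E_1\ll Te^{(2h-2\sigma-2\alpha)n}.
\]
Put $f=(1-\cL_s)^{-1}F$ and substitute $F=f-\cL_sf$. This gives
\begin{equation}\label{identity}
\widetilde Z_n(s)=\mu(f)+E_1+E_2,\qquad\mu=\sum_ae^{-sr_a}\delta_{\eta_a},
\end{equation}
where $a$ runs through the elements of $\mathcal A_n$ ending in $\cQ$, and
\[
E_2=\sum_u\sum_x\Big(e^{-sr_{ux}}f(\eta_{ux})-e^{-s(r_u+B_{\eta_u}(xo))}f(x^{-1}\eta_u)\Big).
\]
The inner sum is over the inner edges that continue $u$.

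Consider the $O(e^{hk})$ terms with $k\le|u|<k+1$. By Lemmas \ref{approx} and \ref{arcs}, the two lengths in each term differ by $O(e^{-2\alpha k})$, and the two arguments of $f$ are joined by an arc of length $O(e^{-2\alpha k})$. These arcs have bounded overlap, because an arc of length $e^{-\beta k}$ contains $O(1)$ of the directions $\eta_{ux}$. Using $\norm f_\infty\ll T^{1/2}\norm f_T$ and Cauchy--Schwarz, we find
\[
E_2\ll\norm f_T\sum_{k\ge n-O(1)}e^{-\sigma k}\big(T^{3/2}e^{(h-2\alpha)k}+Te^{(h/2-\alpha)k}\big).
\]
Since $h<2\alpha$, the series defining $E_1$ and $E_2$ converge for $\sigma>0$. Taking $n$ fixed, we deduce the first claims from \eqref{identity} and Proposition \ref{resolvent}.

Now let $T\le e^{\beta n}\le T^2$ and $\sigma>\beta/2\ge h/2$. By \eqref{ineq},
\[
E_1\ll T^{1/2}e^{(h-2\sigma)n},\qquad E_2\ll T^{1/2}e^{(h/2-\sigma)n}\norm f_T .
\]
By Lemma \ref{approx}(iii), on each $U_q$ we have $F=\int e^{-sG(\cdot,\xi)}d\mu'(\xi)+F_1$, where $\mu'=\sum_be^{-s|b|}\delta_{\xi_b}$ is supported in $V_q$ and
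\[
\norm{F_1}_T\ll Te^{(h-\sigma-2\alpha)n}\le e^{(h/2-\sigma)n}.
\]
Proposition \ref{resolvent} and Lemma \ref{osc} give
\[
\norm f_T\ll\norm F_T\ll T^{-\nu/2}\norm{\mu'}_T^*+e^{(h/2-\sigma)n}.
\]
By Lemma \ref{dual} and Proposition \ref{pairs}, the mean squares of $\norm\mu_T^*$ and $\norm{\mu'}_T^*$ are
\[
\ll T^{1+\e}e^{-2\sigma n}\big(e^{hn}+e^{2hn}T^{-2h/\beta}\big)\ll T^{1+\e}e^{(h-2\sigma)n}.
\]
We take $\nu=1-\e$ and apply Cauchy--Schwarz in \eqref{identity}.
\end{proof}

For $n=R/2$ and $T=e^{hR/3}$ this estimate gives exactly Selberg's exponent. The next one goes further. Write $R=2n+m$, and let $\mathcal S$ be the set of paths $axb$ with $a\in\mathcal A_n$, $x\in\mathcal X_m$ and $\big||b|-n\big|\le C_1$. We choose the constant $C_1$ so that $\mathcal S$ contains every $\gamma$ with $|d(z,\gamma w)-R|\le1$. All elements of $\mathcal S$ satisfy $d(z,\gamma w)=R+O(1)$.

\begin{prop}\label{critical}
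Suppose that $T$ is large, $e^{2\beta m}\le T\le e^{\beta n}$, and $R\ll\log T$. Then, for bounded $\sigma$,
\begin{multline*}
\mathbb E_T\Big|\sum_{\gamma\in\mathcal S}e^{s(R-d(z,\gamma w))}\Big|\\
\ll T^{1/2+\e}\Big(e^{hn}\sum_{x\in\mathcal X_m}J_x^{-1/2}+e^{h(R+m)}T^{-2h/\beta}\Big)+Te^{hR-2\alpha n}.
\end{multline*}
\end{prop}
\begin{proof}
By Lemma \ref{approx},
\[
d(z,axbo)=r_{ax}+|b|+G(\eta_{ax},\xi_b)+O(e^{-2\alpha n}).
\]
Dropping the error costs $O(Te^{hR-2\alpha n})$. Note that $e^{-2\alpha n}\le1/T\ll J_x^{-1}$.

Fix $x$, from $q$ to $q'$. Then $a$ and $b$ vary independently. By Lemma \ref{arcs} we may split the $a$ into $O(1)$ classes, in each of which
\[
\eta_{ax}=\eta_0+\zeta_a/J_x,\qquad\zeta_a\ll1,
\]
with a fixed $\eta_0=x^{-1}\eta_1$, $\eta_1\in U_q$, and with the $\eta_{ax}$ in the same arc of $U_{q'}$ as $\eta_0$. We also restrict $\xi_b$ to one arc of $V_{q'}$. By Lemma \ref{twist} the function
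\[
\Psi(\zeta,\xi)=J_x\big(G(\eta_0+\zeta/J_x,\xi)-G(\eta_0,\xi)\big)
\]
satisfies the hypotheses of Lemma \ref{osc}, uniformly in $x$. Put $r_b'=|b|+G(\eta_0,\xi_b)$. The sum to be estimated is
\[
e^{sR}\sum_{a,b}e^{-sr_{ax}}e^{-sr_b'}e^{-(s/J_x)\Psi(\zeta_a,\xi_b)}.
\]
We apply Lemmas \ref{osc} and \ref{dual} with $\Lambda=T/J_x$ and $\nu=1-\e$. The mean absolute value of the sum is then
\begin{equation}\label{onex}
\ll T^\e(T/J_x)^{1/2}(Q_x+Q_x').
\end{equation}
Here $Q_x$ counts the pairs $a,a'$ with
\[
|r_{ax}-r_{a'x}|\le1/T,\qquad|\eta_{ax}-\eta_{a'x}|\le T^{\e-1},
\]
and $Q_x'$ counts the pairs $b,b'$ with
\[
|r_b'-r_{b'}'|\le1/T,\qquad|\xi_b-\xi_{b'}|\le J_xT^{\e-1}.
\]
The diagonal pairs contribute $O(e^{hn})$ to each count. This gives the first term in the statement.

A pair $a\ne a'$ gives points $(ax)^{-1}z$ and $(a'x)^{-1}z$ as in Proposition \ref{pairs}, with $\delta=T^{\e-1}$. For a pair $b\ne b'$, Lemma \ref{arcs} gives $|\xi_{xb}-\xi_{xb'}|\ll T^{\e-1}$. By \eqref{cocycle} and two applications of Lemma \ref{approx}(iii),
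\[
r_b'=B_{\eta_0}(bo)+O(1/T)=|xb|+G(\eta_1,\xi_{xb})-B_{\eta_1}(xo)+O(1/T).
\]
Hence $|xb|-|xb'|\ll T^{\e-1}$, and the points $xbo$ and $xb'o$ are also as in Proposition \ref{pairs}, with $\delta\ll T^{\e-1}$. In both cases the points are at distance $n+m+O(1)$ from $o$, and they determine $x$ and the pair of paths up to $O(1)$ choices. So the number of off-diagonal pairs, summed over all $x$, is
\[
\ll e^{2h(n+m)}T^{-2h/\beta+2\e}.
\]
We insert this in \eqref{onex}, and use $J_x\gg1$ and $2(n+m)=R+m$.
\end{proof}

\section{Proof of the main theorems}
We write $X=e^{hR}$ and $N(R)=N(z,w,X)$. By \eqref{ineq} the interval $(\beta/2,2h/3)$ is not empty. We fix $\sigma$ in its middle third so that $Z$ has no pole on the line $\Re s=\sigma$. Three small parameters $\kappa$, $\rho$ and $\e$ will be chosen in this order, depending only on $M$.

\subsection{Smoothing the count}
Let $\omega\ge0$ be smooth, supported in $[-1,1]$, with integral $1$. Put $\Omega(s)=\int\omega(y)e^{sy}dy$ and let $T_0\asymp e^{(h/3+\rho)R}$. Then
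\[
N^*(R):=\int N(R+y/T_0)\,\omega(y)\,dy=\frac1{2\pi i}\int_{(h+1)}Z(s)e^{sR}\,\Omega(s/T_0)\frac{ds}s,
\]
and
\begin{equation}\label{sandwich}
N^*(R-1/T_0)\le N(R)\le N^*(R+1/T_0).
\end{equation}
By Proposition \ref{long} we may move the contour to $\Re s=\sigma$, crossing finitely many poles. They contribute
\[
\mathcal M(R)+O(e^{(2h/3-\rho+\e)R}),\qquad\mathcal M(R)=\sum_{\Re s>\sigma}\operatorname{Res}\frac{Z(s)e^{sR}}s .
\]
The function $\mathcal M$ has the form of the main term in Theorem \ref{main}, and changing $R$ by $1/T_0$ changes it by at most the same error.

We split the remaining integral by a smooth dyadic partition of unity in $t$. Apart from a piece with bounded $t$, this gives $O(R)$ relevant pieces
\[
I(T)=\int\chi(t/T)Z(s)e^{sR}\,\Omega(s/T_0)\frac{dt}s,\qquad T=e^{\tau R},
\]
with $\chi$ supported in $1/2\le|t|\le2$. Indeed, the rapid decay of $\Omega$ makes the range $\tau>h/3+2\rho$ negligible. The range $|t|\ll e^{\rho R}$ contributes $O(e^{(\sigma+2\rho)R})$. For $\tau>\rho$, integration by parts gives
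\begin{equation}\label{local}
\int\chi(t/T)e^{sy}\,\Omega(s/T_0)\frac{dt}s\ll_Ae^{\sigma y}(T|y|)^{-A}
\end{equation}
for every $A$. So if $n\ll R$, the terms of $Z_n$ with $|d(z,\gamma w)-R|\ge1$ contribute $O(1)$ to $I(T)$, and so does any subset of them.

\subsection{Frequencies below $X^{1/3}$}
Let $\rho<\tau\le h/3-\rho$ and take
\[
n=\min\big(2\tau R/\beta,\ (R-C_0-1)/2\big).
\]
Then $T\le e^{\beta n}\le T^2$, and $Z_n$ is negligible by \eqref{local}. Proposition \ref{long} gives
\[
I(T)\ll T^{1/2+\e}e^{\sigma R-(2\sigma-h)n}.
\]
If the minimum is attained by its second entry, this is $O(T^\e e^{(2h/3-\rho/2)R})$. Otherwise $\tau\le\beta/4$, and the exponent is linear in $\tau$. Up to $O(\e)$ it equals $\sigma R$ at $\tau=0$, and $(h/2+\beta/8)R$ at $\tau=\beta/4$. Both $\sigma$ and $h/2+\beta/8$ are smaller than $2h/3$.

\subsection{Frequencies near $X^{1/3}$}
Let $h/3-\rho<\tau\le h/3+2\rho$, and put $n'=2\tau R/\beta$. As $\beta<4h/3$, we have $2n'\ge(1+c_1)R$, with $c_1>0$ independent of $\rho$ when $\rho$ is small. By Proposition \ref{long}, $\widetilde Z_{n'}$ contributes to $I(T)$ at most
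\[
O\big(T^{1/2+\e}e^{hR/2-c_1(\sigma-h/2)R}\big).
\]
By \eqref{local} we may replace $Z_{n'}$ by the sum over the set $\mathcal S$, formed with $m=\kappa R$ and $n=(1-\kappa)R/2$. For small $\kappa$ and $\rho$ the hypotheses of Proposition \ref{critical} hold. Using Lemma \ref{pressure}, we obtain $I(T)\ll e^{(\Theta+O(\rho+\e))R}$, where $\Theta$ is the largest of
\[
\frac{2h}3-c_1\Big(\sigma-\frac h2\Big),\qquad\frac{2h}3-c_0\kappa,\qquad\frac{7h}6-\frac{2h^2}{3\beta}+h\kappa,\qquad\frac{4h}3-\alpha(1-\kappa).
\]
The first two numbers are smaller than $2h/3$. For small $\kappa$ so are the last two, because $\beta<4h/3$ and $h<3\alpha/2$. We fix such a $\kappa$, and then take $\rho$ and $\e$ small enough.

Combining the three ranges with \eqref{sandwich}, we find
\[
N(R)=\mathcal M(R)+O(e^{(2/3-c)hR})
\]
with $c>0$ depending only on $M$. This proves Theorem \ref{main}.

\begin{proof}[Proof of Theorem \ref{annuli}]
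By Theorem \ref{main} and Margulis' theorem, $\mathcal M(R)-C(z,w)e^{hR}$ is an exponential polynomial of size $o(e^{hR})$. Hence all its exponents have real part less than $h$. Its derivative with respect to $X$ therefore tends to $0$, so its increment between $X$ and $X+Y$ is $o(Y)$. The error term $O(X^{2/3-c})$ is also $o(Y)$.
\end{proof}

\end{document}
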